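\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\epsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\vbl}{\mathrm{vbl}}
\newcommand{\Pre}{\mathrm{Pre}}
\newcommand{\hd}{\mathrm{hd}}
\newcommand{\lt}{\mathrm{lt}}
\newcommand{\hv}{\mathrm{hv}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{\Large The Lov\'asz Local Lemma in Deterministic Polynomial Time\\ without Exponent Slack}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lov\'asz Local Lemma (LLL) guarantees that a $k$-CNF formula is satisfiable if each clause meets at most $2^k/e-1$ others, and the randomized algorithm of Moser and Tardos finds a satisfying assignment. Deterministic polynomial-time algorithms have needed either a constant dependency degree or a loss in the exponent, such as the bound $2^{k/(1+\eps)}/e-1$ of Chandrasekaran, Goyal and Haeupler. We remove both restrictions. We give a deterministic algorithm that satisfies every $k$-CNF formula of dependency degree at most $2^k/e-1$, in polynomial time with an exponent independent of $k$. More generally, the algorithm works in the Moser--Tardos framework whenever Shearer's condition holds with a multiplicative slack $1+1/\mathrm{polylog}(M)$. Here $M$ bounds the size of the instance and the reciprocals of the probability bounds. The dependency degree and the number of variables per event are unrestricted. If each event has polylogarithmically many variables, the general LLL condition with weights at most $1/2$ suffices with no slack at all.
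\end{abstract}

\section{Introduction}

The Lov\'asz Local Lemma \cite{EL} shows that many bad events can be avoided simultaneously when each is unlikely and depends on few others. A random point typically avoids them all with exponentially small probability, so finding such a point is a problem in its own right. For randomized algorithms it was solved by Moser and Tardos \cite{MT}. This paper asks how much of their result survives without randomness.

\subsection{The Lov\'asz Local Lemma}

Let $\A$ be a finite set of events with a dependency graph $G$. Write $\Gamma(A)$ for the set of neighbors of $A$, and $\Gamma^+(A)=\Gamma(A)\cup\{A\}$. Given $x:\A\to(0,1)$, put
\[
x'(A)=x(A)\prod_{B\in\Gamma(A)}(1-x(B)).
\]

\begin{theorem}[\cite{EL}]
If $\Pr[A]\le x'(A)$ for every $A\in\A$, then with positive probability no event of $\A$ occurs.
\end{theorem}

If all probabilities are at most $p$ and all degrees are at most $d$, the choice $x(A)=1/(d+1)$ gives the symmetric condition $ep(d+1)\le1$. Our running example is a $k$-CNF formula under a uniformly random assignment, with one event for each clause. Here $p=2^{-k}$ and the condition reads $d\le 2^k/e-1$. This bound is asymptotically tight \cite{GST}.

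\subsection{Previous work}

Beck \cite{Beck} gave the first algorithm for the LLL. Moser and Tardos \cite{MT} reached the full LLL condition with a randomized algorithm, and Kolipaka and Szegedy \cite{KS} extended their analysis to Shearer's condition \cite{Shearer}. Deterministic polynomial-time algorithms have been known in two regimes.

The first has \emph{multiplicative slack}, $\Pr[A]\le(1-\eps)x'(A)$, and a dependency degree bounded by a constant \cite{MT}. Moser and Tardos asked whether the degree bound can be dropped. The second regime, due to Chandrasekaran, Goyal and Haeupler \cite{CGH}, allows any degree but needs \emph{exponent slack}, $\Pr[A]\le x'(A)^{1+\eps}$ for a constant $\eps>0$. They left the removal of this slack as an open problem. Haeupler and Harris \cite{HH} and Harris \cite{Harris} simplified and generalized their result, still with exponent slack. All these algorithms list witness structures explicitly, and under constant multiplicative slack the list has length $m^{O(\log d)}$ for $m$ events. Mishra and Tsintsilidas \cite{MTs} recently formalized both regimes in bounded arithmetic, and they again raise the case of multiplicative slack with growing degree. Table~\ref{tab} compares the results for $k$-CNF formulas.

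\begin{table}[ht]
\centering
\begin{tabular}{|l||c|c|}\hline
 & Dependency degree & Polynomial time for\\ \hline\hline
Beck \cite{Beck}, as analyzed in \cite{MR} & $2^{k/16}/4$ & all $k$\\ \hline
Moser, Tardos \cite{MT} & $(1-\eps)(2^k/e-1)$ & constant $k$\\ \hline
Chandrasekaran, Goyal, Haeupler \cite{CGH} & $2^{k/(1+\eps)}/e-1$ & all $k$\\ \hline
This paper & $2^k/e-1$ & all $k$\\ \hline
\end{tabular}
\caption{Deterministic algorithms for $k$-CNF formulas; $\eps>0$ is a constant.}\label{tab}
\end{table}

Our starting point is a different algorithm, due to Harvey, Srivastava and Vondr\'ak \cite{HSV}. It fixes the variables one at a time, guided by the independence polynomial, and takes time $2^{\tilde O(\sqrt n)}$ for $n$ variables and constant slack. We also need a counting algorithm for graphs of unbounded degree. The closest result of this kind is by Yin and Zhang \cite{YZ}, who give a deterministic approximation scheme for the hard-core model on general graphs with any fixed slack. Like us, they expand the vertex-deletion recursion and compress the resulting sums of products. We need non-uniform negative activities and a slack that tends to zero, and we prove the required statement from scratch. Our compression step is kernel herding \cite{CWS}, which Lacoste-Julien, Lindsten and Bach \cite{LLB} used in place of resampling in particle filters.

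\medskip\noindent{\bf Organization.} Section~\ref{sec:prelim} fixes the framework and Section~\ref{sec:results} states the results. Section~\ref{sec:tech} outlines the ideas. Section~\ref{sec:trees} introduces the trees on which the proofs rest, and Section~\ref{sec:count} shows how to count them. Section~\ref{sec:alg} presents the LLL algorithm and proves the main results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Algorithmic Framework}

We use the model of \cite{MT,CGH}. There are independent random variables $P_1,\dots,P_n$, each taking at most $D$ values, all of positive probability. There are $m$ events, and the event $A$ is determined by a given set $\vbl(A)$ of variables. Two distinct events are adjacent in $G$ if they share a variable. For every partial assignment $\sigma$, the rational number $\Pr[A\mid\sigma]$ can be computed in time $t_C$. A {\bf good evaluation} is a full assignment under which no event occurs.

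\subsection{Shearer's Condition}

Let $G$ be a graph on a set $V$. For $y\in\mathbb R_{\ge0}^V$ and $U\subseteq V$ define
\[
Z_U(y)=\sum_{\substack{J\subseteq U\\ \text{independent}}}(-1)^{|J|}\prod_{A\in J}y_A,
\qquad
\Sh=\{y\ge0: Z_U(y)>0\text{ for all }U\subseteq V\}.
\]
Membership in $\Sh$ is {\bf Shearer's condition}. It is the weakest LLL condition that depends only on $G$ and on the probabilities \cite{Shearer}. We use two known facts.

\begin{fact}[{\cite[Theorem 2.10]{SS}}]\label{fact:SS}
The set $\Sh$ is closed under decreasing coordinates. A vector $y\ge0$ lies in $\Sh$ if and only if the Taylor series of $-\ln Z_V$ about $0$ converges absolutely at $y$.
\end{fact}

\begin{fact}[\cite{FP,BFPS}]\label{fact:CE}
Let $y\ge 0$. Suppose there are $\nu_A>0$ such that $y_A\sum_J\prod_{B\in J}\nu_B\le\nu_A$ for all $A$, where $J$ ranges over the independent subsets of $\Gamma^+(A)$. Then $y\in\Sh$.
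\end{fact}

Taking $\nu_A=x(A)/(1-x(A))$ shows that $x'\in\Sh$ for every $x$.

\section{Results}\label{sec:results}

Throughout, $c\ge1$ is a fixed constant and $M\ge\max\{m,n,3\}$ is an integer given to the algorithm. As in \cite{CGH}, $M$ also bounds the reciprocals of the probability bounds in the hypothesis.

\begin{theorem}\label{thm:main}
Let $\eps=(\ln M)^{-c}$. Suppose there are numbers $p_A\ge\max\{\Pr[A],1/M\}$ such that $(1+\eps)p\in\Sh$. Then a good evaluation can be found deterministically in time polynomial in $M$, $D$ and $t_C$.
\end{theorem}

The algorithm does not need to know the numbers $p_A$. The theorem applies whenever $(1+\eps)\Pr[A]\le x'(A)$ and $x'(A)\ge2/M$ for all $A$. In particular, it applies to every symmetric instance with $(1+\eps)ep(d+1)\le1$, for some $M=O(m+n)$.

A slack as small as $(\ln M)^{-c}$ is often present automatically.

\begin{theorem}\label{thm:noslack}
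Suppose that each event depends on at most $(\ln M)^c$ variables, and that some $x:\A\to(0,1/2]$ satisfies $x'(A)\ge\max\{\Pr[A],1/M\}$ for all $A$. Then a good evaluation can be found deterministically in time polynomial in $M$, $D$ and $t_C$.
\end{theorem}

\begin{corollary}\label{cor:sat}
There is a deterministic polynomial-time algorithm that, given any $k$ and any $k$-CNF formula in which each clause shares variables with at most $2^k/e-1$ other clauses, outputs a satisfying assignment.
\end{corollary}

The degrees of our polynomials depend only on $c$. They are very large, and we make no attempt to reduce them.

Increasing $M$ weakens all of these hypotheses. We therefore assume from now on that $M$ exceeds a sufficiently large constant depending on $c$. In particular, each fixed power of $\ln M$ that appears below is much smaller than $M$.

\section{Techniques}\label{sec:tech}

This section is informal and is not used in the proofs. Think of a $k$-CNF formula with $m$ clauses and slack $1+\eps$.

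\subsection{Rounding with the Independence Polynomial}

The clauses containing a given variable form a clique in $G$. Hence $Z_V$, evaluated at the conditional probabilities of the clauses, is an affine function of the distribution of that variable. So the variable has a value that does not decrease $Z_V$, and repeating this yields a satisfying assignment \cite{HSV}. The difficulty is in evaluating $Z_V$. Its logarithm is a sum over witness trees. The rounding may drive the instance close to the boundary of $\Sh$, where trees of polynomial size matter.

\subsection{A Truncated Potential}

We discount the trees that have more than $S=\mathrm{polylog}(m)$ vertices. This spoils the affine structure. However, the error in a step is governed by the sizes of the trees that pass through the variable being fixed, and we are free to choose that variable. If the trees rooted at some clause are small on average, we fix a variable of that clause. Otherwise the trees of every clause are large on average, so a tiny decrease of all activities shrinks the potential considerably. The total decrease needed is a small fraction of $\eps$.

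The remaining error is of second order. We absorb it by using the strictly concave function $q^{1-\eta}$ of each conditional probability $q$. This resembles exponent slack, but $\eta$ is only about $\eps/\log m$, so it costs just a factor $1+O(\eps)$.

\subsection{Counting Trees without Listing Them}

We still have to sum over trees of size $S$, subject to pairwise constraints between their vertices. We assemble them from parts, and keep only a small sample of the possibilities for each part. A sample is good if it has small mean square error against the rest of the tree. This error is a quadratic form, whose coefficient for two parts is the weight of the completions compatible with both. Given these coefficients, a good sample can be chosen greedily.

The coefficients are as hard to compute as the original sum. But we may replace the measure on completions by any larger measure of polynomial mass. Dropping all constraints inside the completion would permit dynamic programming, but could inflate the mass by $2^{\Omega(S)}$. We instead cut the completion into about $\sqrt{\log m}$ pieces, drop only the constraints between pieces, and handle each piece recursively. Since $S$ is polylogarithmic, the recursion has constant depth.

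\section{The Canonical Witness Structure}\label{sec:trees}

\subsection{Definitions}

Let $G$ be a graph on $V\subseteq\{1,\dots,m\}$. For $U\subseteq V$ put
\[
F^U=-\ln Z_U,\qquad
\mu_A^U=\frac{y_A\,Z_{U\setminus\Gamma^+(A)}}{Z_U}\quad(A\in U),\qquad
Y^U=\sum_{A\in U}\mu_A^U ,
\]
and let $\mu_A^U=0$ for $A\notin U$. We omit the superscript when $U=V$. We also view each such function $f$ as a formal power series $f(ty)=\sum_s f_s(y)t^s$. We write $\dot f$ for the series with coefficients $sf_s$, and $f\preceq g$ if $f_s\le g_s$ for all $s$. Since $y_A\,\partial F^U/\partial y_A=\mu_A^U$, we have $\dot F^U=Y^U$.

A {\bf witness tree} is a finite rooted tree labeled by $V$ in which the children of a vertex labeled $A$ have distinct labels from $\Gamma^+(A)$. Children are listed in increasing order of their labels. The {\bf weight} $y^\tau$ of a tree or forest $\tau$ is the product of $y_A$ over the labels of its vertices. For $B\in\Gamma^+(A)$ let
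\[
\Pre(A,B)=\{A'\in\Gamma^+(A):A'<B\}.
\]
A witness tree is {\bf canonical} if, whenever a vertex labeled $A$ has a child labeled $B$, no label from $\Pre(A,B)$ occurs in the subtree of that child. Taking a subtree, or deleting one, preserves this property.

An {\bf $(A,j)$-forest} is the list of subtrees below the root of a canonical tree with root label $A$, provided that all children of the root have labels greater than $j$. The list may be empty. Let $W(A,j)$ be the total weight of all $(A,j)$-forests.

\subsection{Properties}

The first lemma is a form of the vertex-deletion recursion used in \cite{SS,Weitz}.

\begin{lemma}\label{lem:trees}
The coefficient $\mu^U_{A,s}$ is the total weight of the canonical trees with $s$ vertices, root label $A$ and all labels in $U$. Hence the coefficients of $\mu_A^U$, $Y^U$ and $F^U$ are nonnegative, and they are nondecreasing in $U$ and in $y$.
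\end{lemma}

\begin{proof}
For every $U$ and $B$ we have $Z_{U\setminus\{B\}}=Z_U(1+\mu_B^U)$. Deleting the elements of $\Gamma^+(A)$ in increasing order gives, for $A\in U$,
\[
\mu_A^U=y_A\prod_{B\in\Gamma^+(A)}\bigl(1+\mu_B^{U\setminus\Pre(A,B)}\bigr).
\]
This recursion determines the coefficients by induction on $s$. The sums over canonical trees satisfy it as well.
\end{proof}

By Fact~\ref{fact:SS}, and because $\Sh$ is open in the orthant, all these series converge at points of $\Sh$. Conversely, if $\sum_sY_s(y)<\infty$ then $y\in\Sh$.

\begin{lemma}\label{lem:slack}
(a) If $\gamma>0$ and $e^\gamma y\in\Sh$, then $\mu_A(y)\le1/\gamma$ for all $A$.

(b) Suppose that $e^{2\gamma}y\in\Sh$, that $\gamma\ge1/M$, and that $y_A\ge M^{-4}$ for all $A$. Then $1\le W(A,j)\le M^5$ and $\sum_{B\in\Gamma^+(A)}\mu_B(y)\le 5(\ln M)/\gamma$.
\end{lemma}

\begin{proof}
(a) Multiplying the single coordinate $y_A$ by $e^\gamma$ multiplies $Z_V$ by $1-(e^\gamma-1)\mu_A$. This factor must be positive.

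(b) We have $1\le W(A,j)\le W(A,0)=\mu_A/y_A\le M^5$. The series $g=Y-Y^{V\setminus\Gamma^+(A)}$ counts the trees that use a label from $\Gamma^+(A)$, so $\sum_{B\in\Gamma^+(A)}\mu_B\preceq g$. Put $z=e^\gamma y$. By (a),
\[
\gamma\sum_sg_s(y)\le\sum_s\frac{e^{\gamma s}}{s}\,g_s(y)
=\ln\frac{Z_{V\setminus\Gamma^+(A)}(z)}{Z_V(z)}=\ln\frac{\mu_A(z)}{z_A}\le5\ln M.\qedhere
\]
\end{proof}

The next lemma plays the part of the range lemmas in \cite{MT,CGH}: trees of bounded size control all trees.

\begin{lemma}\label{lem:range}
Let $S\le M$ be even and let $\kappa S\ge36\ln M$. Suppose that $y_A\ge M^{-3}$ for all $A$ and that $\sum_{s\le S}Y_s(y)\le M^4$. Then $z=e^{-\kappa/2}y$ satisfies $\sum_sY_s(z)\le eM^4$. In particular $z\in\Sh$.
\end{lemma}

\begin{proof}
The \emph{tail} of a non-root vertex consists of that vertex, its later siblings, and all their descendants. Equivalently, it consists of the vertex, the tail of its first child and the tail of its next sibling. Take a canonical tree. As long as some tail has at least $S/2$ vertices, remove a minimal such tail and call it a piece. Every piece has between $S/2$ and $S-1$ vertices. What remains at the end is a canonical tree with at most $S/2$ vertices, which we call the top.

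A piece whose parent has label $A$ is an $(A,0)$-forest. Adding the root $A$ turns it into a canonical tree with at most $S$ vertices. So the possible pieces under the label $A$ have total $y$-weight at most $M^4/y_A\le M^7$. Their total $z$-weight is at most $M^7e^{-\kappa S/4}\le M^{-2}$.

Each piece, and the top, has at most $S$ empty first-child or next-sibling slots. The original tree is recovered by specifying which piece, if any, fills each slot. Let $g_i$ be the largest total $z$-weight of the ways to fill one slot with pieces nested to depth at most $i$. Then $g_0=0$ and $g_{i+1}\le M^{-2}(1+g_i)^S$. By induction $g_i\le e/M^2\le1/S$ for all $i$. Summing over tops gives $\sum_sY_s(z)\le M^4(1+1/S)^S\le eM^4$.
\end{proof}

\begin{lemma}\label{lem:clique}
Let $K\subseteq V$ be a clique, and put $u=\sum_{B\in K}\mu_B$ and $R=Y-Y^{V\setminus K}$. Then $u\preceq R$ and $\dot u=R(1+u)$. Moreover, $\mu_AR\preceq\dot\mu_A$ for every $A\in K$.
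\end{lemma}

\begin{proof}
The series $R$ counts the trees that use a label from $K$, so $u\preceq R$. An independent set meets $K$ at most once, so $Z_{V\setminus K}=Z_V(1+u)$. Thus $F-F^{V\setminus K}=\ln(1+u)$, and differentiation gives $R=\dot u/(1+u)$. Finally, $\mu_A=f\cdot(1+u)$, where
\[
f=y_A\exp\bigl(F^{V\setminus K}-F^{V\setminus\Gamma^+(A)}\bigr).
\]
Since $K\subseteq\Gamma^+(A)$, the coefficients of $f$ are nonnegative. Therefore $\dot\mu_A\succeq f\dot u=\mu_AR$.
\end{proof}

\section{Counting Algorithm}\label{sec:count}

In this section we prove the following theorem.

\begin{theorem}\label{thm:count}
Let $G$ have at most $M$ vertices. Let $y$ be a rational vector with $y_A\ge M^{-4}$ for all $A$ and with $e^{2\gamma}y\in\Sh$. Suppose that $s$ and $1/\gamma$ are at most $(\ln M)^c$. Then $\mu_{A,s}(y)$ can be computed deterministically to within $M^{-c}$, in time polynomial in $M$ and the bit length of $y$.
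\end{theorem}

We first solve an abstract version of the problem.

\subsection{Grammars with Conflicts}

A {\bf grammar} has a finite set of {\bf types} and a finite set of {\bf rules}. Each type $\alpha$ has a size $|\alpha|\in\{0,\dots,S\}$, and exactly one type, denoted $\bot$, has size $0$. Each rule $\pi$ has a rational weight $w_\pi\ge0$ and three types $\hd\,\pi$, $\lt\,\pi$ and $\hv\,\pi$ (head, light and heavy). These satisfy
\[
|\hd\,\pi|=1+|\lt\,\pi|+|\hv\,\pi|,\qquad |\lt\,\pi|\le|\hv\,\pi|.
\]
Some unordered pairs of rules are declared to {\bf conflict}. For sets of rules, we write $T\sim T'$ if no rule of $T$ conflicts with a rule of $T'$.

We define {\bf $(\alpha,\zeta)$-segments} recursively. For $\alpha=\zeta$ there is only the empty segment. Otherwise a segment consists of a rule $\pi$ with head $\alpha$, an $(\lt\,\pi,\bot)$-segment and an $(\hv\,\pi,\zeta)$-segment. Its {\bf spine} is $\pi$ followed by the spine of the last of these. A segment has $|\alpha|-|\zeta|$ rules, and its weight is the product of their weights. It is {\bf valid} if no two of its rules conflict.

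A {\bf measure} will mean a finite nonnegative measure on sets of rules, and $|\nu|$ denotes the total mass of $\nu$. Let $\nu\circ\nu'$ be the image of $\nu\times\nu'$ under the map $(T,T')\mapsto T\cup T'$. Define $\nu*\nu'$ in the same way, but using only the pairs with $T\sim T'$. Both products are associative and commutative, and $\nu*\nu'\le\nu\circ\nu'$.

Let $X[\alpha,\zeta]$ be the measure to which each valid $(\alpha,\zeta)$-segment contributes its weight, placed on its set of rules. Thus $X$ is a matrix of measures. Given positive numbers $W_\alpha$, we define the norm of such a matrix by
\[
\|Q\|=\max_\alpha\frac1{W_\alpha}\sum_\zeta|Q[\alpha,\zeta]|\,W_\zeta .
\]

\begin{prop}\label{prop:grammar}
Suppose a grammar has at most $M^c$ types and at most $M^c$ rules, and $S\le(\ln M)^c$. Suppose there are numbers $W_\alpha\in[1,M^c]$ with $W_\bot=1$, and a number $C\in[1,(\ln M)^c]$, such that
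\begin{equation}\label{eq:G}
\sum_{\pi:\ \hd\,\pi=\alpha}w_\pi W_{\lt\,\pi}W_{\hv\,\pi}\le CW_\alpha\ \text{ for all }\alpha,
\qquad\text{and}\qquad \|X\|\le C .
\end{equation}
Then all masses $|X[\alpha,\zeta]|$ can be computed deterministically to within $M^{-c}$, in time polynomial in $M$ and the bit length of the weights.
\end{prop}

The numbers $W_\alpha$ are used only in the analysis. Note that the hypotheses survive the deletion of rules.

We begin by balancing the recursion, in the manner of Valiant, Skyum, Berkowitz and Rackoff \cite{VSBR}. Let $[\pi]$ be the unit mass on $\{\pi\}$. Let $\I$ be the diagonal matrix whose diagonal entries are the unit mass on $\emptyset$. Define
\[
\T(Q_1,Q_2,Q_3)[\alpha,\zeta]=\sum_\pi w_\pi\,[\pi]*Q_1[\alpha,\hd\,\pi]*Q_2[\lt\,\pi,\bot]*Q_3[\hv\,\pi,\zeta],
\]
where the sum is over the rules with $|\hd\,\pi|>(|\alpha|+|\zeta|)/2\ge|\hv\,\pi|$. Define $\T_\circ$ likewise, with $\circ$ in place of $*$. Summing first over $\zeta$, then over the rules with a given head, and then over heads, we obtain from \eqref{eq:G} that
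\begin{equation}\label{eq:norm}
\|\T(Q_1,Q_2,Q_3)\|\le\|\T_\circ(Q_1,Q_2,Q_3)\|\le C\,\|Q_1\|\,\|Q_2\|\,\|Q_3\|.
\end{equation}
Put $X^{(0)}=\I$ and $X^{(h)}=\I+\T(X^{(h-1)},X^{(h-1)},X^{(h-1)})$.

\begin{lemma}\label{lem:balance}
We have $X^{(h)}\le X$ for all $h$. Equality holds for $h=H:=2\lfloor\log_2S\rfloor+2$.
\end{lemma}

\begin{proof}
The spine of a nonempty $(\alpha,\zeta)$-segment contains exactly one rule $\pi$ from the sum defining $\T$. Removing $\pi$ splits the segment into three segments. The original is valid exactly when these three are valid and there is no conflict among them and $\pi$. So $X^{(h)}$ counts the valid segments whose recursive splitting has depth at most $h$.

The two parts on the spine have at most half as many rules as the whole. So does the light part when $\zeta=\bot$. The light part is always an $(\lt\,\pi,\bot)$-segment, so two levels of splitting at least halve the number of rules.
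\end{proof}

\subsection{Compression}

For a measure $\xi$ define the {\bf kernel} $k_\xi(T,T')=\xi\{E:E\sim T\text{ and }E\sim T'\}$. The next lemma is the standard analysis of herding \cite{CWS}, with approximate kernel values.

\begin{lemma}\label{lem:herd}
Let $|\xi|\le\Lambda$, where $\Lambda\ge16$. Suppose we are given a measure $\nu$ explicitly, together with the values of $k_\xi$ on its support to within $1/N$. In time polynomial in $N$ and the input size, we can find a measure $\tilde\nu$, supported on at most $N$ sets and with $|\tilde\nu|=|\nu|$, such that
\[
\bigl|\,|\xi'*\tilde\nu|-|\xi'*\nu|\,\bigr|\le\Lambda\,|\nu|\sqrt{2/N}\qquad\text{for every measure }\xi'\le\xi .
\]
\end{lemma}

\begin{proof}
We may assume $|\nu|=1$. In $L^2(\xi)$ let $f_T(E)=\mathbf 1[E\sim T]$, and let $\psi_T=f_T-\mathbb E_{\nu}f$, where $\mathbb E_\nu$ averages over $T$. The inner product of $f_T$ and $f_{T'}$ is $k_\xi(T,T')$. So we know the inner products of the $\psi_T$ to within $4/N$. Also $\mathbb E_\nu\psi_T=0$ and $\mathbb E_\nu\|\psi_T\|_2^2\le\Lambda$.

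Suppose $T_1,\dots,T_j$ have been chosen, where $j<N$, and put $\Sigma_j=\sum_{i\le j}\psi_{T_i}$. The increment $\|\Sigma_j+\psi_T\|_2^2-\|\Sigma_j\|_2^2$ has $\nu$-mean at most $\Lambda$. We can estimate it to within $4(2j+1)/N\le8$. Let $T_{j+1}$ minimize the estimate. Its true increment is at most $\Lambda+16\le2\Lambda$, so in the end $\|\Sigma_N\|_2^2\le2\Lambda N$.

Let $\tilde\nu$ be the empirical distribution of $T_1,\dots,T_N$. By the Cauchy--Schwarz inequality,
\[
\bigl|\,|\xi'*\tilde\nu|-|\xi'*\nu|\,\bigr|=\frac1N\Bigl|\int\Sigma_N\,d\xi'\Bigr|\le\frac1N\int|\Sigma_N|\,d\xi\le\frac{\sqrt\Lambda\,\|\Sigma_N\|_2}{N}.\qedhere
\]
\end{proof}

\subsection{The Algorithm and Its Analysis}

\begin{proof}[Proof of Proposition~\ref{prop:grammar}]
Let $r=\lfloor\frac12\log_3\ln M\rfloor$. Then $3^r\le\sqrt{\ln M}$, and $H/r$ is bounded by a constant. We prove the following statement by induction on $j$.

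\begin{quote}
For every constant $b\ge1$ and every $h\le\min\{jr,H\}$, the masses of the entries of $X^{(h)}$ can be computed to within $M^{-b}$ in polynomial time, for every grammar that satisfies the hypotheses.
\end{quote}

The exponent may depend on $b$, $c$ and $j$. By Lemma~\ref{lem:balance} we need only a constant value of $j$, so this proves the proposition. The case $j=0$ is trivial. For the inductive step, put
\[
h'=\max\{0,h-r\},\qquad \Lambda=\lceil M^{3c+2}\rceil,\qquad N=\lceil\Lambda^8M^{2b}\rceil .
\]
View $X^{(h)}$ as a formula on the complete ternary tree of height $h$. The leaves hold $\I$, and each inner node applies $\I+\T$ to its three children.

\medskip\noindent{\bf Algorithm 1: Estimating the masses of $X^{(h)}$}
\begin{enumerate}
\item At each leaf $v$, set $\hat X_v=\tilde X_v=\I$.
\item Visit the inner nodes $v$ in post-order. If $v$ has children $v_1,v_2,v_3$, then:
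\begin{enumerate}
\item Compute $\hat X_v=\I+\T(\tilde X_{v_1},\tilde X_{v_2},\tilde X_{v_3})$ explicitly.
\item For each entry $a=(\alpha,\zeta)$, obtain $\tilde X_v[a]$ from $\hat X_v[a]$ by Lemma~\ref{lem:herd}, using the measure $\xi_{v,a}$ defined below.
\end{enumerate}
\item Output the masses of the entries of $\hat X_{\mathrm{root}}$.
\end{enumerate}

\paragraph{Environments.} Let $o$ be a proper ancestor of $v$, and consider the path from $v$ to $o$. At $v$, place the matrix whose entry $a$ is the unit mass on $\emptyset$ and whose other entries are zero. Each node of the path other than $o$ has two siblings. At a sibling $w$ to the left of the path, place $\tilde X_w$, which is computed before $v$ is visited. At a sibling of height $i$ to the right of the path, place $X^{(i)}$. Now apply $\T$, without adding $\I$, at the successive nodes of the path above $v$. Call the matrix obtained at $o$ the environment $E_{o,v,a}$.

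Define $\bar E_{o,v,a}$ in the same way with two changes. Use $\T_\circ$ on the path, and replace each $X^{(i)}$ by $\bar X^{(i)}$, where
\[
\bar X^{(i)}=X^{(i)}\quad(i\le h'),\qquad
\bar X^{(i)}=\I+\T_\circ(\bar X^{(i-1)},\bar X^{(i-1)},\bar X^{(i-1)})\quad(i>h').
\]
Then $E_{o,v,a}\le\bar E_{o,v,a}$ entry by entry. Let $\xi_{v,a}$ be the sum of all entries of $\bar E_{o,v,a}$ over all proper ancestors $o$ of $v$.

Thus $\xi_{v,a}$ is given by a formula built from $\T_\circ$ and $\I$. Apart from the matrix at $v$, its \emph{inputs} are matrices $\tilde X_w$, and matrices $X^{(i)}$ with $i\le h'$. There are at most $2H^23^r\le M$ occurrences of inputs.

\paragraph{Mass of the environments.} Suppose that all inputs have norm at most $2C$. By \eqref{eq:norm} and induction on $i$, every sibling carries a matrix of norm at most $(4C^2)^{3^r}$. The matrix at $v$ has norm at most $M^c$. Hence
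\[
\|\bar E_{o,v,a}\|\le M^c\,C^H(4C^2)^{2H3^r}\le M^{c+1},
\]
because $H\ln(4C^2)=O((\ln\ln M)^2)$ and $3^r\le\sqrt{\ln M}$. The entries of a matrix $Q$ have total mass at most $M^{2c}\|Q\|$. Therefore $|\xi_{v,a}|\le\Lambda$.

\paragraph{Computing the kernel.} Fix $T$ and $T'$, and let $U$ be the set of rules that conflict with no rule of $T\cup T'$. Then $k_{\xi_{v,a}}(T,T')$ is the mass that $\xi_{v,a}$ gives to subsets of $U$. This quantity is additive under $+$ and multiplicative under $\circ$. So it can be computed by evaluating the formula on numbers, once it is known for each entry of each input.

The matrices $\tilde X_w$ are explicit. For $X^{(i)}$ with $i\le h'$, we need the masses of $X^{(i)}$ in the grammar whose rule set is $U$. By the inductive hypothesis we can compute nonnegative estimates of these to within $\delta=1/(\Lambda^2N)$. Each input is then changed by at most $M^{2c}\delta$ in norm. Since $\|X^{(i)}\|\le C$, the estimated inputs also have norm at most $2C$.

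The formula is affine in each occurrence of an input, with nonnegative coefficients. By the mass bound above, changing one occurrence changes the result by at most $\Lambda M^{2c}\delta$. The total error is at most $M\Lambda M^{2c}\delta\le1/N$, as Lemma~\ref{lem:herd} requires.

\paragraph{Error.} We show by induction in post-order that every node $o$, of height $i$ say, satisfies
\begin{equation}\label{eq:err}
\bigl|\,|\hat X_o[a']|-|X^{(i)}[a']|\,\bigr|\le M^{-b}/\Lambda\qquad\text{for all entries }a'.
\end{equation}
This implies $\|\tilde X_o\|=\|\hat X_o\|\le C+M^{2c}/\Lambda\le2C$, and hence $|\hat X_o[a']|\le\Lambda$. So when we come to $o$, the two preceding paragraphs apply to every proper descendant of $o$.

Start with the exact formula for $X^{(i)}$ on the subtree of $o$. Go through the inner nodes $v\ne o$ of this subtree in post-order, and replace the value at $v$ by $\tilde X_v$. At the end the value at $o$ is $\hat X_o$. Just before the replacement at $v$, the value there is $\hat X_v$, and the siblings along the path to $o$ hold exactly the matrices used to define $E_{o,v,a}$. Since $\T$ is linear in each argument, the replacement changes the mass of the entry $a'$ at $o$ by
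\[
\sum_a\Bigl(\bigl|E_{o,v,a}[a']*\tilde X_v[a]\bigr|-\bigl|E_{o,v,a}[a']*\hat X_v[a]\bigr|\Bigr).
\]
We have $E_{o,v,a}[a']\le\xi_{v,a}$. By Lemma~\ref{lem:herd}, each term is at most $\Lambda^2\sqrt{2/N}$ in absolute value. There are at most $3^HM^{2c}\le\Lambda/2$ pairs $(v,a)$. The total change is therefore at most $\Lambda^3/\sqrt N\le M^{-b}/\Lambda$, which proves \eqref{eq:err}.

\paragraph{Running time.} Each entry of $\hat X_v$ is supported on at most $1+M^cN^3$ sets. So there are polynomially many kernel evaluations, and each makes at most $H$ recursive calls with inverse polynomial precision. The bit length of the masses grows by a constant factor per level, and so it stays polynomial.
\end{proof}

It remains to write canonical trees as a grammar.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Since $\mu_{A,1}=y_A$, we may assume $s\ge2$. Put $S=s-1$ and $L=5(\ln M)/\gamma$.

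There is a type $(a,b,A,j)$ of size $b-a+1$ for all $1\le a\le b\le S$, all $A\in V$ and all $0\le j\le m$. It stands for the $(A,j)$-forests whose vertices are numbered $a,\dots,b$ in preorder. A tuple with $b<a$ denotes $\bot$.

For each such type, each $B\in\Gamma^+(A)$ with $B>j$, and each $b'\in\{a,\dots,b\}$, there is a rule of weight $y_B$ with that type as its head. The rule says that vertex $a$ has label $B$ and that its subtree occupies the numbers $a,\dots,b'$. Its other two types are $(a+1,b',B,0)$ and $(b'+1,b,A,B)$. The smaller one is light, with ties broken in favor of the first. The rule conflicts with every rule that gives a vertex in $\{a+1,\dots,b'\}$ a label from $\Pre(A,B)$.

The valid $((a,b,A,j),\bot)$-segments correspond bijectively to the $(A,j)$-forests with $b-a+1$ vertices. Thus $\mu_{A,s}=y_A\,|X[(1,S,A,0),\bot]|$, where $y_A<1$.

We verify \eqref{eq:G} with $W_\alpha=W(A,j)$ for $\alpha=(a,b,A,j)$. By Lemma~\ref{lem:slack}, these numbers lie in $[1,M^5]$. The rules with head $\alpha$ contribute at most
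\[
S\sum_{B\in\Gamma^+(A),\,B>j}y_B\,W(B,0)\,W(A,B)\le SL\,W(A,j),
\]
since $y_BW(B,0)=\mu_B$ and $W(A,B)\le W(A,j)$.

Next we bound $\sum_\zeta|X[\alpha,\zeta]|W_\zeta$. The term $\zeta=\bot$ is at most $W(A,j)$. A valid segment with $\zeta\ne\bot$ describes an $(A,j)$-forest $\tau$ with fewer than $S$ vertices, together with one gap in the numbering. The gap comes either after the last root of $\tau$, or after the last child of some vertex $v$ of $\tau$ (which may have no children). Given $\alpha$, the forest $\tau$ and the place of the gap determine the segment.

If the gap comes after the last root, then $y^\tau W_\zeta$ is the total weight of the $(A,j)$-forests that begin with the trees of $\tau$. Each forest is counted for at most $S$ choices of $\tau$. These segments contribute at most $S\,W(A,j)$.

Otherwise, let $B$ be the label of $v$, and split $\tau$ into the subtree $\tau_v$ of $v$ and the remaining $(A,j)$-forest $\tau'$. By the argument just given, the sum of $y^{\tau_v}W_\zeta$ over all choices of $\tau_v$ is at most $Sy_BW(B,0)=S\mu_B$. Given $\tau'$, there are at most $S$ choices for the parent of $v$, counting the case where $v$ is a root. For each of them, the sum of $\mu_B$ over the possible labels $B$ is at most $L$, by Lemma~\ref{lem:slack}. These segments contribute at most $S^2L\,W(A,j)$.

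So \eqref{eq:G} holds with $C=1+S+SL+S^2L$. Now apply Proposition~\ref{prop:grammar} with a larger constant in place of $c$.
\end{proof}

\section{Deterministic Algorithm}\label{sec:alg}

We now prove Theorem~\ref{thm:main}. Put $\ell=\ln M$ and
\[
\eta=\frac{\eps}{30\ell},\qquad
\beta=\frac{600\ell}{\eps},\qquad
\kappa=\frac{\eta}{112\beta^2},\qquad
S=2\Bigl\lceil\frac{18\ell}{\kappa}\Bigr\rceil,\qquad
\lambda=M^{-45}.
\]
Then $\beta$, $1/\kappa$ and $S$ are polylogarithmic in $M$, and $M^{36}\le e^{\kappa S}\le M^{37}$. The algorithm uses irrational quantities only through approximations to $O(\log M)$ bits.

\subsection{The Potential}

For a power series $f$ define
\[
\br f=\sum_s\chi_sf_s,\qquad\text{where}\quad\chi_s=\min\{1,e^{-\kappa(s-S)}\}.
\]
The definition gives $e^{-\kappa s'}\chi_s\le\chi_{s+s'}\le\chi_s\chi_{s'}$. Since $\chi_{s'}\le1$, it follows that
\begin{equation}\label{eq:chi}
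0\le\chi_s\chi_{s'}-\chi_{s+s'}\le\kappa s'\,\chi_s\chi_{s'} .
\end{equation}
In particular, $\br{fg}\le\br f\br g$ if $f$ and $g$ have nonnegative coefficients.

For a set $V$ of events, with the induced dependency graph, and a vector $y$ on $V$, put
\[
\Phi=\br Y,\qquad\phi_A=\br{\mu_A},\qquad\omega_A=\br{\dot\mu_A}.
\]
Thus $\Phi=\sum_A\phi_A$, and $\omega_A/\phi_A$ is an average size of the trees rooted at $A$. By Lemma~\ref{lem:trees}, $\Phi$ does not increase when we decrease $y$ or delete events. We call $y$ {\bf safe} if $\Phi(y)\le M^4$ and $y_A\ge M^{-3}$ for all $A\in V$.

\begin{lemma}\label{lem:safe}
Let $y$ be safe. Then $e^{-\kappa/2}y\in\Sh$, the series defining $\Phi$ converges absolutely in a neighborhood of $y$, and $\sum_ss^2\chi_sY_s\le M^{42}$. Moreover, all $\phi_A$ and $\omega_A$ can be computed to within a factor $1\pm M^{-4}$ in time polynomial in $M$.
\end{lemma}

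\begin{proof}
Lemma~\ref{lem:range} gives $e^{-\kappa/2}y\in\Sh$ and $Y_s\le eM^4e^{\kappa s/2}$. Hence $\chi_sY_s\le eM^{41}e^{-\kappa s/2}$, which proves the first three claims.

Both $\phi_A$ and $\omega_A$ are at least $y_A\ge M^{-3}$. The terms with $s>4S$ contribute at most $M^{42}e^{-2\kappa S}\le M^{-30}$ to either of them. Let $z$ be a rational vector within a factor $1\pm M^{-10}$ of $e^{-\kappa}y$. For $s\le4S$ we have $\mu_{A,s}(y)=(1\pm M^{-9})e^{\kappa s}\mu_{A,s}(z)$ and $e^{\kappa s}\le M^{148}$. Also $z_A\ge M^{-4}$ and $e^{\kappa/4}z\in\Sh$. So Theorem~\ref{thm:count}, with a suitable constant, gives each $\mu_{A,s}(z)$ to within $M^{-160}$. This is enough.
\end{proof}

\subsection{The Algorithm and Its Analysis}

The state of the algorithm is a partial assignment $\sigma$ and a scalar $\theta$. These determine
\[
V=\{A:\Pr[A\mid\sigma]>0\},\qquad
q_A(\sigma)=\Pr[A\mid\sigma]+M^{-3},\qquad
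y_A=\theta\,q_A(\sigma)^{1-\eta}.
\]

\medskip\noindent{\bf Algorithm 2: Deterministic LLL Algorithm}
\begin{enumerate}
\item Let $\sigma$ be empty and let $\theta=1+\eps/10$.
\item While $V\ne\emptyset$:
\begin{enumerate}
\item Compute estimates $\tilde\phi_A$ and $\tilde\omega_A$ for all $A\in V$, as in Lemma~\ref{lem:safe}.
\item \emph{Scaling step.} If $\tilde\omega_A>2\beta\tilde\phi_A$ for all $A\in V$, multiply $\theta$ by $1-\lambda$.
\item \emph{Assignment step.} Otherwise, choose $A\in V$ with $\tilde\omega_A\le2\beta\tilde\phi_A$, and an unassigned variable $P_i\in\vbl(A)$. Let $K=\{B\in V:P_i\in\vbl(B)\}$. Extend $\sigma$ by the value $v$ of $P_i$ that minimizes
\[
\sum_{B\in K}\tilde\omega_B\,\frac{q_B(\sigma,P_i=v)}{q_B(\sigma)},
\]
and multiply $\theta$ by $1-M^{-3}$.
\end{enumerate}
\item Assign the remaining variables arbitrarily and output the assignment.
\end{enumerate}

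We will show that every iteration starts with
\begin{equation}\label{eq:inv}
\Phi\le M^3\qquad\text{and}\qquad\theta\ge1+\eps/20 .
\end{equation}
In such a state $y$ is safe. The assignment step is then well defined. Indeed, Lemma~\ref{lem:safe} gives $y_A<e^{\kappa/2}<\theta$ for each $A\in V$. So $0<\Pr[A\mid\sigma]<1$, and $A$ has an unassigned variable.

\begin{lemma}\label{lem:scale}
If \eqref{eq:inv} holds, a scaling step multiplies $\Phi$ by at most $1-\lambda\beta/2$.
\end{lemma}

\begin{proof}
We have $\omega_A\ge\beta\phi_A$ for all $A$, so $\sum_ss\chi_sY_s\ge\beta\Phi$. Use the inequality $(1-\lambda)^s\le1-s\lambda+s^2\lambda^2/2$ and Lemma~\ref{lem:safe}. The new potential is at most $(1-\lambda\beta)\Phi+\lambda^2M^{42}/2$. Since $\Phi\ge M^{-3}$, the last term is at most $\lambda\Phi/2$.
\end{proof}

The following lemma is the heart of the analysis.

\begin{lemma}\label{lem:assign}
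If \eqref{eq:inv} holds, an assignment step does not increase $\Phi$.
\end{lemma}

\begin{proof}
The set $K$ is a clique that contains $A$. Let $u$ and $R$ be as in Lemma~\ref{lem:clique}.

\emph{The clique contributes little.} By Lemma~\ref{lem:clique} and the bound $\chi_{s+s'}\ge e^{-\kappa s}\chi_{s'}$,
\[
\omega_A\ge\br{\mu_AR}\ge\br R\sum_se^{-\kappa s}\mu_{A,s}\ge\br R\sum_s(1-\kappa s)\chi_s\mu_{A,s}=\br R\,(\phi_A-\kappa\omega_A).
\]
The choice of $A$ gives $\omega_A\le3\beta\phi_A$, and $3\beta\kappa\le1/2$. Hence $\br R\le6\beta$.

\emph{A path to the new state.} For $B\in K$ write $q_B=q_B(\sigma)$ and $q_B^*=(1-M^{-3})\,q_B(\sigma,P_i=v)$. For $h\in[0,1]$ put
\[
y_B(h)=\theta\bigl((1-h)q_B+hq^*_B\bigr)^{1-\eta}\quad(B\in K),\qquad y_B(h)=y_B\quad(B\notin K).
\]
All these coordinates are at least $\theta(1-M^{-3})M^{-3}\ge M^{-3}$. The state after the step is obtained from $y(1)$ by decreasing coordinates and deleting events. So it suffices to show that $\Phi(h):=\Phi(y(h))$ satisfies $\Phi(1)\le\Phi(0)$.

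Primes will denote derivatives with respect to $h$, and all series are taken at $y(h)$. For $B\in K$ let $\delta_B=y_B'/y_B$. Then $y_B''=-\frac{\eta}{1-\eta}\,\delta_B^2\,y_B$. Define
\[
a=\sum_{B\in K}\delta_B\,\mu_B,\qquad b=\sum_{B\in K}\delta_B^2\,\mu_B .
\]
Because $K$ is a clique, $Z_V$ is an affine function of the vector $(y_B)_{B\in K}$. Therefore $-Z_V'/Z_V=a$ and $Z_V''/Z_V=\frac\eta{1-\eta}b$. This gives the identities of formal series $F'=a$ and $F''=a^2-\frac\eta{1-\eta}b$. Recall that $Y=\dot F$. Wherever $y(h)$ is safe, Lemma~\ref{lem:safe} allows us to differentiate term by term, and we obtain
\begin{equation}\label{eq:der}
\Phi'=\br{\dot a},\qquad\Phi''\le2\br{\dot a\,a}-\eta\br{\dot b}.
\end{equation}

\emph{The path starts downhill.} The mean of $q_B(\sigma,P_i=v)$ over a random value $v$ of $P_i$ is $q_B$. So the minimum in the assignment step is at most $\sum_{B\in K}\tilde\omega_B$. It follows that
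\[
\sum_{B\in K}\omega_B\,\frac{q_B^*}{q_B}\le(1-M^{-3})\,\frac{1+M^{-4}}{1-M^{-4}}\sum_{B\in K}\omega_B\le\sum_{B\in K}\omega_B .
\]
Hence $\Phi'(0)=(1-\eta)\sum_{B\in K}\omega_B(q_B^*/q_B-1)\le0$.

\emph{The path stays downhill.} Let $r(h)$ be the value of $\br R$ at $y(h)$. Then $\Phi(h)-r(h)=\br{Y^{V\setminus K}}$ does not depend on $h$, and $r(0)\le6\beta$. Let $h^*\in[0,1]$ be maximal such that $r\le7\beta$ on $[0,h^*]$. The maximum exists because $r$ is a sum of nonnegative continuous functions, and so is lower semicontinuous. On $[0,h^*]$ we have $\Phi\le M^3+7\beta\le M^4$, so $y(h)$ is safe. On this interval Lemma~\ref{lem:clique} gives
\[
\br{\dot u}=\br{R(1+u)}\le r(1+r)\le56\beta^2 .
\]
By the Cauchy--Schwarz inequality, $a_s^2\le b_su_s$. Using \eqref{eq:chi} and then Cauchy--Schwarz once more,
\begin{align*}
\br{\dot a\,a}-\br{\dot a}\br a
&=\sum_{s,s'}(\chi_{s+s'}-\chi_s\chi_{s'})\,s\,a_sa_{s'}\\
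&\le\kappa\Bigl(\sum_ss\chi_s|a_s|\Bigr)^2
\le\kappa\br{\dot b}\br{\dot u}\le\frac\eta2\,\br{\dot b}.
\end{align*}
Together with \eqref{eq:der}, this yields
\[
\Phi''\le2\br a\,\Phi'\qquad\text{on }[0,h^*].
\]
So $\Phi'(h)\exp(-2\int_0^h\br a)$ is nonincreasing, and therefore $\Phi'\le0$ on $[0,h^*]$. In particular $r(h^*)\le r(0)\le6\beta$. Since $y(h^*)$ is safe, $r$ is continuous near $h^*$. Maximality now forces $h^*=1$, and so $\Phi(1)\le\Phi(0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
At the start we have $q_A\le(1+M^{-2})p_A\le e^{\eps/10}p_A$. Also $q_A^{-\eta}\le M^{3\eta}=e^{\eps/10}$ and $\theta\le e^{\eps/10}$. Hence
\[
e^{\eps/3}y_A\le e^{0.64\eps}p_A\le(1+\eps)p_A ,
\]
so $e^{\eps/3}y\in\Sh$. Lemma~\ref{lem:slack}(a) gives $\Phi\le3m/\eps\le M^3$. Thus \eqref{eq:inv} holds initially.

Suppose \eqref{eq:inv} has held at the start of every iteration up to and including the current one. Let $J$ be the number of scaling steps before the current iteration. Since $V\ne\emptyset$, Lemmas~\ref{lem:scale} and~\ref{lem:assign} give
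\[
M^{-3}\le\Phi\le M^3e^{-J\lambda\beta/2},\qquad\text{so}\qquad J\lambda\le\frac{12\ell}\beta=\frac\eps{50}.
\]
There are at most $n\le M$ assignment steps in total. After the current iteration we therefore have
\[
\theta\ge(1+\eps/10)(1-\eps/50-\lambda-M^{-2})\ge1+\eps/20,
\]
and $\Phi$ has not increased. This proves that \eqref{eq:inv} always holds.

It follows that the algorithm stops after at most $n+1+1/\lambda$ iterations. By Lemma~\ref{lem:safe}, each takes time polynomial in $M$, $D$ and $t_C$. When it stops, every event has conditional probability $0$, so every completion of $\sigma$ is a good evaluation.
\end{proof}

\subsection{Removing the Slack}

\begin{proof}[Proof of Theorem~\ref{thm:noslack}]
Let $k=\lfloor\ell^c\rfloor$. Each set $\Gamma^+(A)$ is a union of at most $k$ cliques, one for each variable of $A$. Put $\delta=10^{-5}(k\ell)^{-2}$ and $\eps'=\delta/(100\ell)$. We show that $(1+\eps')x'\in\Sh$. Theorem~\ref{thm:main} then applies with $p=x'$ and with $2c+4$ in place of $c$.

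Let $\nu_B=x(B)/(1-x(B))\le1$ and $\Pi_A=\prod_{B\in\Gamma^+(A)}(1+\nu_B)$. Then $x'(A)=\nu_A/\Pi_A$, and so $\sum_{B\in\Gamma^+(A)}x(B)\le\ln\Pi_A\le\ell$. Select each $B\in\Gamma^+(A)$ independently with probability $x(B)$, and let $g_A$ be the probability that two adjacent events are selected. The sum in Fact~\ref{fact:CE} equals $(1-g_A)\Pi_A$.

Call $B$ \emph{small} if $x(B)\le1/(100k)$, and \emph{large} otherwise. Put $\delta_B=\delta$ for small $B$ and $\delta_B=\delta/(10\ell)$ for large $B$. We apply Fact~\ref{fact:CE} with the numbers $(1+\delta_B)\nu_B$. Raising the $\nu_B$ in this way can only increase $g_A$. It multiplies $\Pi_A$ by at most $e^{\Delta_A}$, where $\Delta_A=\sum_{B\in\Gamma^+(A)}x(B)\delta_B\le\delta\ell$. So it is enough to prove that
\[
(1+\eps')(1-g_A)\,e^{\Delta_A}\le1+\delta_A .
\]
Since $\eps'\le\delta_A/10$, this holds if $\Delta_A\le0.6\,\delta_A$. It also holds if $g_A\ge5\delta\ell$. We check that one of these is always true. Call the sum of $x(B)$ over a set its mass. A set of mass at least $w$, where $w\le1$, contains a selected event with probability at least $w/2$.

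Suppose $A$ is small. If the small events in $\Gamma^+(A)$ have mass at most $1/2$, then $\Delta_A\le\delta/2+\delta/10=0.6\,\delta_A$. Otherwise one of the $k$ cliques contains small events of mass at least $1/(2k)$. These split into two sets, each of mass at least $1/(5k)$. Hence $g_A\ge(10k)^{-2}\ge5\delta\ell$.

Suppose $A$ is large. If $\Gamma(A)$ has mass at most $1/(100\ell)$, then $\Delta_A\le\delta_A/2+\delta/(100\ell)=0.6\,\delta_A$. Otherwise $A$ and one of its neighbors are both selected with probability at least $\frac1{100k}\cdot\frac1{200\ell}\ge5\delta\ell$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sat}]
If $m<2^k$, a random assignment violates fewer than one clause in expectation, and the method of conditional expectations applies. So assume $k\le\log_2m$. Let $d<m$ be the maximum dependency degree. The case $d=0$ is trivial. For $d\ge1$ put $x(A)=1/(d+1)\le1/2$. Then
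\[
x'(A)\ge\frac1{e(d+1)}\ge\max\Bigl\{2^{-k},\frac1{3m}\Bigr\}.
\]
Apply Theorem~\ref{thm:noslack} with $M=n+3m+2$, $D=2$ and $c=2$.
\end{proof}

\section{Conclusion}

Neither bounded degree nor exponent slack is needed to make the LLL deterministic, and for $k$-CNF formulas the classical bound is reached exactly. Several questions remain. For events with more than polylogarithmically many variables we still need a slack of $1+1/\mathrm{polylog}(M)$, and we do not know how to remove it. As in \cite{CGH}, our running time depends on the smallest probability bound. The argument uses that the events containing a variable form a clique, so it does not cover the lopsided LLL. Finally, our algorithm is sequential and far from practical. It would be interesting to obtain a small exponent, or an NC algorithm, under the same hypotheses.

\end{document}
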